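\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Laws and invariant measures for groups of surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ghys asked whether a group of diffeomorphisms of a closed surface must either preserve a probability measure or contain a non-abelian free group. We answer this question for all groups that satisfy a law: in class $C^{1+\alpha}$, such a group preserves a probability measure on every non-empty closed invariant set. In higher dimension, we show that a counterexample would have a stationary measure with a positive, a zero and a negative Lyapunov exponent.
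\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Margulis \cite{Ma}, a group of homeomorphisms of the circle either preserves a probability measure or contains a free group on two generators. Ghys asked whether the same holds for diffeomorphisms of a surface (see \cite[\S1]{HM}). The alternative is now known on several spaces of dimension at most one: see Hurtado--Militon \cite{HM} and Malicet--Militon \cite{MM} for certain groups acting on Cantor sets, Duchesne--Monod \cite{DM} for dendrites, and Shi--Wang--Yu \cite{SWY} for regular curves. On surfaces there are results for special groups, such as those of Hurtado--Xue \cite{HX} on the torus.

The simplest reason for a group to have no free subgroup is that it satisfies a law. Groups of bounded exponent and $n$-Engel groups are examples. A law does not imply amenability \cite{Ad}, so it does not give invariant measures on general compact spaces. This is an obstacle in the Burnside problem for surfaces, where the results of Guelman--Liousse \cite{GL} for periodic groups on the torus and of Hurtado--Kocsard--Rodr\'{\i}guez-Hertz \cite{HKR} on the sphere assume an invariant measure or area. Laws for actions in dimension one were studied by Navas \cite{Na}. For isometric actions on CAT(0) spaces, Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW} recently proved that random walks on groups of bounded exponent have zero drift.

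Here we answer Ghys's question for every group that satisfies a law.

\subsection{Presentation of the results}
Throughout, $M$ is a closed Riemannian manifold of dimension $d$, and $G$ is a group of $C^{1+\alpha}$ diffeomorphisms of $M$, with $0<\alpha\le1$. A \emph{law} of $G$ is a non-trivial element of a free group which becomes the identity under every substitution of elements of $G$ for its letters.

\begin{theorem}[Main Theorem]\label{t:main}
Suppose that $M$ is a surface, and let $K\subset M$ be a non-empty closed $G$-invariant set. Then $K$ carries a $G$-invariant probability measure, or $G$ satisfies no law.
\end{theorem}

In the second case there are, for every $\ell$, two elements of $G$ with no relation of length at most $\ell$. Indeed, finitely many non-trivial normal subgroups of a free group have non-trivial intersection. These elements depend on $\ell$. We do not obtain a free subgroup, and we leave Ghys's question open for groups without a law.

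\begin{corollary}\label{c:area}
If $G$ satisfies a law and acts minimally on a closed connected surface, then it is topologically conjugate to a group of area-preserving homeomorphisms.
\end{corollary}

\subsection{Organization of the proof}
We call \emph{walk} a symmetric, finitely supported probability measure $\mu$ on $G$. Its support need not generate $G$. A probability measure $\nu$ on $M$ is \emph{stationary} if $\nu=\sum_g\mu(g)\,g_*\nu$. Every non-empty closed invariant set carries an ergodic stationary measure. The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$ of such a measure are determined by
\begin{equation}\label{e:exp}
\lambda_1+\dots+\lambda_i=\inf_{n\ge1}\frac1n\iint\log\|\Lambda^iD_xg\|\,d\mu^{*n}(g)\,d\nu(x),
\end{equation}
where the infimum is also a limit.

The absence of invariant measures forces a negative exponent. Forms of this principle are due to Baxendale \cite{Ba}, Crauel \cite{Cr} and Avila--Viana \cite{AV}. For conformal systems it gives the contraction of whole balls, as in Deroin--Kleptsyn \cite{DK}. On a surface the other exponent may be zero. This happens for every walk when a group acts on the torus by a non-elementary projective action on one factor and by rotations on the other. Our main work is to treat such neutral directions, and we do so in any dimension.

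\begin{main}\label{t:A}
Suppose that $G$ satisfies a law, and that a non-empty closed invariant set $K$ carries no invariant probability measure. Then some walk has an ergodic stationary measure on $K$ with $\lambda_1>0$.
\end{main}

The proof occupies Section~\ref{s:A}. We substitute long random products for the letters of the law and follow the orbit of a point. A random product contracts at a point which is independent of it. But the letters of a law are repeated, and a neutral coordinate could remember a product until its next occurrence. To exclude this, we build a new walk whose steps already contain such repetitions. Either this walk has fewer neutral directions, or it destroys almost no information along them. In the second case stationarity shows that it records almost none either, so the contraction continues to the end of the law, which is absurd.

That neutral directions produce no entropy is an idea of Ledrappier--Young \cite{LY}; see \cite{BRH} for stationary measures. Random products were used to find free subgroups by Aoun \cite{Ao} and, on the circle, by Gilabert Vio \cite{GV}.

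In Section~\ref{s:B} we treat hyperbolic measures, by the shadowing method of Katok \cite{Ka}.

\begin{main}\label{t:B}
If $G$ satisfies a law, then every ergodic stationary measure of every walk has a zero Lyapunov exponent.
\end{main}

At the end of that section we deduce that the measure of Theorem~\ref{t:A} has a positive, a zero and a negative exponent, which is impossible on a surface. The distortion estimates are proved in the appendix.

\section{Non-positive Lyapunov exponents}\label{s:A}

\subsection{Reduction to an inductive step}
We use the following form of the invariance principle.

\begin{lemma}\label{l:IP}
Let $\nu$ be an ergodic stationary measure of a walk $\mu$. If $\lambda_d\ge0$, then $\nu$ is invariant under $\supp\mu$ and all its exponents vanish.
\end{lemma}

\begin{proof}
The invariance is Crauel's theorem \cite[Theorem 6.1]{Cr}; see also \cite[\S2]{BRH}. It implies that $\int\log|\det D_xg|\,d\nu(x)$ changes sign when $g\in\supp\mu$ is replaced by $g^{-1}$. As $\mu$ is symmetric, the exponents have sum zero.
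\end{proof}

The next lemma is a classical argument of Furstenberg--Kifer \cite{FK}.

\begin{lemma}\label{l:unif}
Let $\mu$ be a walk and $K$ a closed invariant set. Suppose that $\lambda_1+\dots+\lambda_i<a$ for all ergodic stationary measures on $K$. Then there is $N\ge1$ such that
\[
\varphi_N(x):=\int\log\|\Lambda^iD_xg\|\,d\mu^{*N}(g)<aN\qquad\text{for all }x\in K.
\]
\end{lemma}

\begin{proof}
Otherwise choose $x_n\in K$ with $\varphi_n(x_n)\ge an$. Let $P$ be the Markov operator of $\mu$. From $\varphi_{n+m}\le\varphi_n+P^n\varphi_m$ we get
$m\varphi_n\le\sum_{t<n}P^t\varphi_m+O_m(1)$. A limit $\nu$ of the measures $\frac1n\sum_{t<n}\mu^{*t}*\delta_{x_n}$ is therefore stationary and satisfies $\int\varphi_m\,d\nu\ge am$ for all $m$. By \eqref{e:exp} and dominated convergence, one of its ergodic components contradicts the hypothesis.
\end{proof}

A group with a law has a law in two letters. Write it as a reduced word, and replace the two letters by $t_1t_2t_3$ and $t_4t_5t_6$. We obtain a law
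\begin{equation}\label{e:law}
w=y_L\cdots y_1,\qquad y_j\in\{t_1^{\pm1},\dots,t_6^{\pm1}\},\quad L\ge3,
\end{equation}
in which \emph{any three consecutive symbols have distinct indices}.

For the rest of this section we fix $w$ and a non-empty closed invariant set $K$, and we assume:
\begin{equation}\label{e:hyp}
\text{for every walk, every ergodic stationary measure on $K$ has }\lambda_1\le0.
\end{equation}
We say that a walk is \emph{$c$-contracting} if all its ergodic stationary measures on $K$ satisfy $\lambda_1+\dots+\lambda_c<0$. For $c=0$ the sum is empty, so no walk is $0$-contracting. Accordingly, $\|\Lambda^0D_xg\|=1$.

\begin{proposition}\label{p:step}
Let $0\le c<d$. If there is a $(c+1)$-contracting walk, then there is a $c$-contracting walk.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:A}]
If the conclusion fails, then \eqref{e:hyp} holds. By compactness of the space of probability measures on $K$, some finite symmetric subset of $G$ has no common invariant measure on $K$. By Lemma~\ref{l:IP} and \eqref{e:hyp}, the uniform measure on this subset is $d$-contracting. Applying Proposition~\ref{p:step} $d$ times gives a $0$-contracting walk, a contradiction.
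\end{proof}

\subsection{Blocks and chains}
We now prove Proposition~\ref{p:step}. Let $\mu$ be $(c+1)$-contracting. By Lemma~\ref{l:unif}, after replacing $\mu$ by a convolution power, there is $\kappa>0$ with
\begin{equation}\label{e:kappa}
\int\log\|\Lambda^{c+1}D_xg\|\,d\mu(g)\le-\kappa\qquad\text{for all }x\in K.
\end{equation}
Below, $n$ is a large integer. The constants $A,C,C_0,C_1$ depend only on $M,K,\alpha,\mu,\kappa$ and $L$, and $C$ may change from line to line.

A \emph{block} is a sequence $b=(g_1,\dots,g_n)$ of elements of $\supp\mu$. It acts by $g_n\circ\dots\circ g_1$, and its inverse is the block $(g_n^{-1},\dots,g_1^{-1})$. A \emph{random block} is one with distribution $\mu^{\otimes n}$. By symmetry, the inverse of a random block is a random block.

For $x\in M$ put $x_t=g_t\cdots g_1x$, and define the \emph{excess}
\begin{multline*}
\cE(b,x)=\max_{0\le s\le t\le n}\log\|D_{x_s}(g_t\cdots g_{s+1})\|\\
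+\Big(\kappa n+\sum_{t=1}^n\log\|\Lambda^{c+1}D_{x_{t-1}}g_t\|\Big)^+ .
\end{multline*}
Both terms are non-negative, and $\cE(b,x)\le C_0n$. A small excess means that $b$ expands little at $x$ and contracts $(c+1)$-dimensional volumes.

A \emph{chain} is a sequence $u=(b_1,\dots,b_j)$ of at most $L+1$ blocks, acting by $b_j\circ\dots\circ b_1$. Its excess and its \emph{defect} are
\[
\cE(u,x)=\sum_{i=1}^j\cE(b_i,b_{i-1}\cdots b_1x),\qquad
\cD(u,x)=\cE(u,x)+\log^-\|\Lambda^cD_xu\|,
\]
where $\log^-=\max(-\log,0)$. We have $\cD(u,x)\le Cn$ and
\begin{equation}\label{e:upper}
\log^+\|\Lambda^cD_xu\|\le c\,\cE(u,x).
\end{equation}

A chain of small defect has exactly $c$ neutral directions. Part (ii) of the next lemma says that if such a chain brings two nearby points together, then its first block has already done so.

\begin{lemma}\label{l:geom}
There is $A\ge1$ such that the following holds for large $n$. Let $k\ge\log n$, and let $x,y\in M$ satisfy $\dist(x,y)\le e^{-Ak}$.
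\begin{itemize}
\item[(i)] If $b$ is a block and $\cE(b,x)\le k$, then $\cE(b,y)\le k+2$.
\item[(ii)] If $u$ is a chain with first block $b$ and $\cD(u,x)\le k$, then
\[
\dist(bx,by)\le e^{Ak}\big(\dist(ux,uy)+e^{-\kappa n}\big).
\]
\end{itemize}
\end{lemma}

The proof is in Section~\ref{s:app}.

\subsection{Two entropy estimates}
We write $H$ for Shannon entropy and $I$ for mutual information. They will be applied only to variables with finitely many values. Put $\rho=e^{-\kappa n}$ and fix a maximal $\rho$-separated subset of $K$. For $x\in K$, let $Z(x)$ be a nearest point of this subset, with ties broken by a fixed order. Thus $\dist(x,Z(x))\le\rho$.

\begin{lemma}\label{l:recover}
Let $n$ be large. Let $u$ be a chain with first block $b$ and let $X$ be a point of $K$, both random, with any joint distribution. Then
\[
H\big(Z(bX)\mid u,Z(uX)\big)\le C\big(\Ex\,\cD(u,X)+\log n\big).
\]
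\end{lemma}

\begin{proof}
Let $k=\lceil\max(\cD(u,X),\log n)\rceil$. This variable takes at most $Cn$ values. For each of them fix a partition of $K$ into at most $Ce^{dAk}$ Borel sets of diameter at most $e^{-Ak}$, and let $Y$ be the piece containing $X$. Then $H(k,Y)\le C\,\Ex k$.

Suppose that $x$ and $y$ are two values of $X$ compatible with the same value of $(u,Z(uX),k,Y)$. Then $\dist(ux,uy)\le2\rho$, and Lemma~\ref{l:geom}(ii) gives $\dist(bx,by)\le3e^{Ak}\rho$. These data therefore leave at most $Ce^{dAk}$ possibilities for $Z(bX)$. Hence
\[
H\big(Z(bX)\mid u,Z(uX)\big)\le H(k,Y)+\Ex\log(Ce^{dAk})\le C\,\Ex k.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:predict}
For every $\varepsilon>0$ there is $\delta(\varepsilon)>0$ such that the following holds for large $n$. If $b$ is a random block and $X$ is a random point of $K$ with $I(b;Z(X))\le\delta(\varepsilon)n$, then $\Ex\,\cE(b,X)\le\varepsilon n$.
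\end{lemma}

\begin{proof}
Let $\eta=\min(\varepsilon/3,\kappa/A)$. We first show that there is $\tau>0$ such that, for large $n$,
\begin{equation}\label{e:LD}
\Prob\big(\cE(b,x)>\eta n\big)\le e^{-\tau n}\qquad\text{for every fixed }x\in K.
\end{equation}
By \eqref{e:kappa}, the partial sums of $\kappa+\log\|\Lambda^{c+1}D_{x_{t-1}}g_t\|$ form a supermartingale with bounded increments. By Azuma's inequality, the second term of $\cE$ exceeds $\eta n/2$ with exponentially small probability.

For the first term, \eqref{e:hyp} allows us to apply Lemma~\ref{l:unif} with $i=1$ and $a=\eta/8$. Let $N$ be the resulting integer. Given $s<t$, cut $g_{s+1},\dots,g_t$ into groups of $N$ maps and a shorter remainder. This bounds $\log\|D_{x_s}(g_t\cdots g_{s+1})\|$ by $\eta n/8+CN$ plus a supermartingale that starts at $0$ and has at most $n$ bounded increments. Azuma's inequality and a union bound over $s,t$ complete the proof of \eqref{e:LD}.

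Now let $\mathcal A$ be the event $\cE(b,Z(X))>\eta n$. By \eqref{e:LD}, it has probability at most $e^{-\tau n}$ under the product of the distributions of $b$ and $Z(X)$. Mutual information is the relative entropy with respect to this product. Restricting to the partition $\{\mathcal A,\mathcal A^c\}$ gives
\[
\tau n\,\Prob(\mathcal A)\le I(b;Z(X))+\log2 .
\]
Outside $\mathcal A$, Lemma~\ref{l:geom}(i) applies to $Z(X)$ and $X$ with $k=\eta n$, because $A\eta\le\kappa$. Therefore
\[
\Ex\,\cE(b,X)\le\eta n+2+\frac{C_0}{\tau}\big(I(b;Z(X))+\log2\big),
\]
and we may take $\delta(\varepsilon)=\varepsilon\tau/(3C_0)$.
\end{proof}

In particular $\Ex\,\cE(b,X)=o(n)$ when $X$ is independent of $b$, uniformly in the distribution of $X$.

\subsection{Proof of Proposition~\ref{p:step}}
Take six independent random blocks. Independently of them, choose uniformly a sequence of $L$ symbols from $\{t_1^{\pm1},\dots,t_6^{\pm1}\}$ in which any two consecutive symbols have distinct indices. Substituting the six blocks for $t_1,\dots,t_6$ gives blocks $b_1,\dots,b_L$. Let $u_j=(b_1,\dots,b_j)$, and let $\mu_j$ be the distribution of $u_j$ as an element of $G$. We record three properties.
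\begin{itemize}
\item For each $j<L$, the blocks $b_j$ and $b_{j+1}$ are independent random blocks.
\item Each $\mu_j$ is a walk. Indeed, the first $j$ symbols are uniformly distributed on a set of words that is closed under inversion.
\item With probability at least $12^{-L}$ the symbols spell the law \eqref{e:law}, and then $u_L$ acts as the identity.
\end{itemize}

Let $\theta_1,\dots,\theta_L$ be positive weights of sum $1$ with $\theta_{j+1}\le\theta_j/2$, so that $\theta_1\ge1/2$. They will be chosen in Step 4, independently of $n$. We claim that the walk
\[
\mu'=\sum_{j=1}^L\theta_j\mu_j
\]
is $c$-contracting for large $n$.

Suppose it is not, and let $\nu$ be an ergodic $\mu'$-stationary measure on $K$ with $\lambda_1+\dots+\lambda_c\ge0$. Let $X_0$ have distribution $\nu$ and let $a$ be a random block, with $X_0$, $a$ and $u_L$ independent. Denote by $(u_j,a)$ the chain $(b_1,\dots,b_j,a)$, and put
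\begin{gather*}
X_j=u_jX_0,\qquad W_j=Z(aX_j),\qquad D_j=\Ex\,\cD\big((u_j,a),X_0\big),\\
\varepsilon_j=\frac1n\,\Ex\,\cE(b_j,X_{j-1}),\qquad \bar\varepsilon=\sum_{j=1}^L\theta_j\varepsilon_j .
\end{gather*}
The variable $W_j$ plays the role of the neutral coordinate of $X_j$. In Steps 1--3, the constants and the terms $o(n)$ do not depend on the weights or on $\nu$.

\subsubsection*{Step 1. The excess controls the defect}
Since $\sum_{j\ge i}\theta_j\le2\theta_i$, we have
\begin{equation}\label{e:sumE}
\sum_j\theta_j\,\Ex\,\cE(u_j,X_0)\le2n\bar\varepsilon .
\end{equation}
Let $g,g'$ have distribution $\mu'$, with $g$, $g'$ and $X_0$ independent. The point $gX_0$ has distribution $\nu$. So \eqref{e:upper} and \eqref{e:sumE} give
\[
\Ex\log^+\|\Lambda^cD_{X_0}(g'g)\|\le4cn\bar\varepsilon .
\]
By \eqref{e:exp} and the choice of $\nu$, we have $\Ex\log\|\Lambda^cD_{X_0}(g'g)\|\ge0$. The same bound therefore holds with $\log^-$ in place of $\log^+$. As $\mu'*\mu'\ge\frac12\sum_j\theta_j\,\mu_1*\mu_j$, it follows that
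\[
\sum_j\theta_j\,\Ex\log^-\|\Lambda^cD_{X_0}(a\circ u_j)\|\le8cn\bar\varepsilon .
\]
Finally $\Ex\,\cE(a,X_j)=o(n)$, by independence. Adding these estimates, we get
\begin{equation}\label{e:step1}
\sum_j\theta_jD_j\le Cn\bar\varepsilon+o(n).
\end{equation}

\subsubsection*{Step 2. The neutral coordinate records little}
Put $h_j=H(W_j\mid a)$ for $0\le j\le L$, and $I_j=I(u_j;W_j\mid a)$ for $1\le j\le L$. By stationarity, the distribution of $X_0$ is the average of those of $X_1,\dots,X_L$ with weights $\theta_j$. All these points are independent of $a$, so concavity of entropy gives
\begin{equation}\label{e:concave}
h_0\ge\sum_{j=1}^L\theta_jh_j .
\end{equation}
Since $X_0$ is independent of $(u_j,a)$, and $b_1$ has the same distribution as $a$, we have $H(Z(b_1X_0)\mid u_j,a)=h_0$. Lemma~\ref{l:recover}, applied to the chain $(u_j,a)$ and the point $X_0$, now yields
\begin{align*}
h_0&\le H(W_j\mid u_j,a)+H\big(Z(b_1X_0)\mid u_j,a,W_j\big)\\
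&\le h_j-I_j+C(D_j+\log n).
\end{align*}
Averaging over $j$ and using \eqref{e:step1} and \eqref{e:concave}, we obtain
\begin{equation}\label{e:step2}
\sum_j\theta_jI_j\le Cn\bar\varepsilon+o(n).
\end{equation}

\subsubsection*{Step 3. The point does not predict the next block}
For $1\le j<L$ put $J_j=I(b_{j+1};Z(X_j))$. Then
\begin{equation}\label{e:split}
J_j\le I(b_{j+1};b_j,a,W_j)+H\big(Z(X_j)\mid b_j,a,W_j\big).
\end{equation}
The block $b_{j+1}$ is independent of $(b_j,a)$. So the first term equals
\[
I(b_{j+1};W_j\mid b_j,a)\le I(u_{j+1};W_j\mid a)=I_j .
\]
The last equality holds because, given $(u_j,a)$, the variable $W_j$ is a function of $X_0$, which is independent of all the blocks.

For the second term we apply Lemma~\ref{l:recover} to the chain $(b_j,a)$ and the point $X_{j-1}$. By \eqref{e:upper} for $u_{j-1}$ and submultiplicativity,
\[
\cD\big((b_j,a),X_{j-1}\big)\le(c+1)\,\cD\big((u_j,a),X_0\big).
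\]
The second term of \eqref{e:split} is thus at most $C(D_j+\log n)$. All terms in the sums \eqref{e:step1} and \eqref{e:step2} are non-negative, so there is a constant $C_1$ such that
\begin{equation}\label{e:step3}
\theta_jJ_j\le C_1n\bar\varepsilon+o(n)\qquad(1\le j<L).
\end{equation}

\subsubsection*{Step 4. Choice of the weights}
Put
\[
\beta=\min\big(1,\tfrac12\,12^{-L}\kappa\big),\qquad C_2=C_1(L+2C_0)+1 .
\]
With $\delta$ as in Lemma~\ref{l:predict}, choose $q_{L-1},q_{L-2},\dots,q_1\in(0,\frac12]$, in this order, so that
\[
C_2q_j\le\delta(\beta\,q_{j+1}\cdots q_{L-1}).
\]
The empty product is $1$. Define the weights by $\theta_{j+1}=q_j\theta_j$ and $\sum\theta_j=1$. We show by induction on $j$ that, for large $n$,
\begin{equation}\label{e:ind}
\theta_j\varepsilon_j\le\beta\theta_L\qquad(1\le j\le L).
\end{equation}
For $j=1$ this holds because $b_1$ and $X_0$ are independent, so that $\varepsilon_1=o(1)$. Suppose it holds for all indices up to some $j<L$. Then
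\[
\bar\varepsilon\le j\beta\theta_L+C_0\sum_{i>j}\theta_i\le(L+2C_0)\,\theta_{j+1}.
\]
By \eqref{e:step3}, we get $J_j\le C_2q_jn$ for large $n$. Lemma~\ref{l:predict} then gives
\[
\varepsilon_{j+1}\le\beta\,q_{j+1}\cdots q_{L-1}=\beta\theta_L/\theta_{j+1},
\]
which completes the induction.

By \eqref{e:ind}, each $\varepsilon_j$ is at most $\beta$. Hence $\Ex\,\cE(u_L,X_0)\le\beta Ln$. On the other hand, suppose that $u_L$ acts as the identity. Then the sum of the $Ln$ numbers $\log\|\Lambda^{c+1}Dg_t\|$ along the orbit of $X_0$ is non-negative, and so $\cE(u_L,X_0)\ge\kappa Ln$. Therefore
\[
\Ex\,\cE(u_L,X_0)\ge12^{-L}\kappa Ln>\beta Ln .
\]
This contradiction proves Proposition~\ref{p:step}.\qed

\section{Hyperbolic case}\label{s:B}

\subsection{Proof of Theorem~\ref{t:B}}
Let $w$ be a law as in \eqref{e:law}. Suppose that a walk $\mu$ has an ergodic stationary measure $\nu$ whose exponents all have absolute value greater than some $\chi>0$. We will find a substitution for which $w$ is not the identity. Blocks are defined from $\mu$ as before.

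\subsubsection*{Lyapunov charts}
Let $\Omega=(\supp\mu)^{\mathbb Z}$, with the measure $\mu^{\mathbb Z}$ and the shift $\sigma$, and let $T(\omega,x)=(\sigma\omega,\omega_0x)$. The measure $\nu$ determines an ergodic $T$-invariant measure $m=\int\delta_\omega\otimes\nu_\omega\,d\mu^{\mathbb Z}(\omega)$ with the same exponents, and $(\omega_0)_*\nu_\omega=\nu_{\sigma\omega}$ almost surely \cite[Chapter I]{LQ}.

Write $\R^d=\R^{d_u}\times\R^{d_s}$, where $d_u$ is the number of positive exponents, and use the maximum of the two Euclidean norms. Let $B(r)$ be the closed ball of radius $r$. Fix $\varepsilon>0$ so small that
\begin{equation}\label{e:eps}
(e^{-\chi}+3\varepsilon)e^{2\varepsilon}<1 .
\end{equation}
The Oseledets--Pesin reduction and the H\"older continuity of the derivatives give the usual Lyapunov charts \cite[\S\S S.2--S.3]{KM}. Namely, for $z=(\omega,x)$ in an invariant set of full measure, there are a linear isomorphism $\Phi_z:\R^d\to T_xM$ and a radius $r(z)>0$, both measurable in $z$, with the following properties.
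\begin{itemize}
\item $e^{-\varepsilon}\le r(Tz)/r(z)\le e^\varepsilon$, and the vectors of $\Phi_zB(2r(z))$ are shorter than half the injectivity radius. We put $\Psi_z=\exp_x\circ\,\Phi_z$.
\item The map $f_z=\Psi_{Tz}^{-1}\circ\omega_0\circ\Psi_z$ is defined on $B(2r(z))$. Its derivative there is within $\varepsilon$ of $A_z=D_0f_z$.
\item $A_z=A_z^u\oplus A_z^s$, with $\|(A_z^u)^{-1}\|\le e^{-\chi}$ and $\|A_z^s\|\le e^{-\chi}$.
\end{itemize}

By Lusin's theorem, there is a compact subset $Q$ of this invariant set, with $m(Q)>1-1/(16L^2)$, on which $\Phi_z$, $A_z$ and $r(z)$ are continuous. By Markov's inequality and Lusin's theorem, there is a compact set $\Omega_0\subset\Omega$ of measure greater than $1-1/(2L)$ on which $\omega\mapsto\nu_\omega$ is continuous and
\begin{equation}\label{e:good}
\nu_\omega\{x:(\omega,x)\in Q\}>1-1/(4L).
\end{equation}

\begin{lemma}\label{l:pseudo}
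Let $\eta>0$. For large $n$, there are a substitution of blocks for $t_1,\dots,t_6$ and points $z_1,\dots,z_L\in Q$ with the following properties. If $b_i$ is the block substituted for $y_i$, then the coordinates $0,\dots,n-1$ of the sequence of $z_i$ form $b_i$. Moreover $T^nz_i\in Q$ for all $i$, and $\dist(T^nz_i,z_{i+1})<\eta$ for $i<L$.
\end{lemma}

\begin{proof}
Substitute six independent random blocks, and let $b_0,b_{L+1}$ be two further independent random blocks. Let $\omega^i\in\Omega$ have the blocks $b_{i-1},b_i,b_{i+1}$ in positions $[-n,2n)$, and new independent coordinates of distribution $\mu$ elsewhere. Three consecutive symbols of $w$ have distinct indices, so $\omega^i$ has distribution $\mu^{\mathbb Z}$.

We can therefore fix an outcome for which the $2L$ sequences $\omega^i$ and $\sigma^n\omega^i$ lie in $\Omega_0$, and for which $(b_i)_*\nu_{\omega^i}=\nu_{\sigma^n\omega^i}$. The sequences $\sigma^n\omega^i$ and $\omega^{i+1}$ agree on $[-n,n)$. By uniform continuity on $\Omega_0$, for large $n$ the measures $\nu_{\sigma^n\omega^i}$ and $\nu_{\omega^{i+1}}$ have a coupling under which the two points are $\eta/2$-close with probability greater than $1-1/(4L)$.

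Choose $x_1$ with distribution $\nu_{\omega^1}$. Given $x_i$, choose $x_{i+1}$ from this coupling, conditionally on its first point being $b_ix_i$. Then $x_i$ has distribution $\nu_{\omega^i}$ for every $i$. Put $z_i=(\omega^i,x_i)$. By \eqref{e:good}, for large $n$ the probability that one of the required conditions fails is less than $3L/(4L)<1$.
\end{proof}

\subsubsection*{Shadowing}
We follow the $L$ orbit segments of Lemma~\ref{l:pseudo} in their charts. At time $0$ we use the chart at $z_1$. At time $(i-1)n+t$, with $1\le t\le n$, we use the chart at $T^tz_i$. Let $r_t$ be the radius at time $t$, and let $F_t$ be the map from time $t$ to time $t+1$ read in these charts.

Each $F_t$ is one of the maps $f_z$, except at a junction, where
\[
F_{in}=f_{z_{i+1}}\circ\Psi_{z_{i+1}}^{-1}\circ\Psi_{T^nz_i}.
\]
By continuity on $Q$, the change of charts in this formula tends to the identity in the $C^1$ topology as $\eta\to0$, and $r(z_{i+1})/r(T^nz_i)$ tends to $1$. So we can fix $\eta$, independently of $n$, such that for all $t$ we have $F_t=A_t+\zeta_t$ on $B(r_t)$, where $A_t$ is one of the maps $A_z$ and
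\[
\|D\zeta_t\|\le2\varepsilon,\qquad|\zeta_t|\le3\varepsilon r_t,\qquad e^{-2\varepsilon}\le r_{t+1}/r_t\le e^{2\varepsilon}.
\]
Define a map $v\mapsto\tilde v$ on $\prod_{t=0}^{Ln}B(r_t)$ by $\tilde v_0^s=0$, $\tilde v_{Ln}^u=0$ and
\[
\tilde v^s_{t+1}=A^s_tv^s_t+\zeta^s_t(v_t),\qquad
\tilde v^u_t=(A^u_t)^{-1}\big(v^u_{t+1}-\zeta^u_t(v_t)\big).
\]
By \eqref{e:eps} it sends this product into itself. Brouwer's theorem gives a fixed point, which is an orbit: $v_{t+1}=F_t(v_t)$.

If $d_u>0$, the derivatives $D_{v_t}F_t$ preserve the cone $|\xi^s|\le|\xi^u|$ and expand its vectors by at least $e^\chi-2\varepsilon>1$. If $d_u=0$, they have norm at most $e^{-\chi}+2\varepsilon<1$. The first and last charts are based at points of $Q$, so their derivatives and the inverses of these are bounded independently of $n$. For large $n$, the derivative of $b_L\circ\dots\circ b_1$ at $\Psi_{z_1}(v_0)$ therefore has norm different from $1$. This contradicts the law $w$ and proves Theorem~\ref{t:B}.\qed

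\subsection{Proof of the Main Theorem}
We prove a statement valid in every dimension.

\begin{theorem}\label{t:three}
Suppose that $G$ satisfies a law, and that a non-empty closed invariant set $K$ carries no invariant probability measure. Then some walk has an ergodic stationary measure on $K$ with a positive, a zero and a negative Lyapunov exponent. In particular $d\ge3$.
\end{theorem}

\begin{proof}
Theorem~\ref{t:A} gives an ergodic stationary measure on $K$ with $\lambda_1>0$. It has $\lambda_d<0$ by Lemma~\ref{l:IP}, and a zero exponent by Theorem~\ref{t:B}.
\end{proof}

Theorem~\ref{t:main} follows at once.

\begin{proof}[Proof of Corollary~\ref{c:area}]
By Theorem~\ref{t:main} there is an invariant probability measure. Minimality implies that it has full support. It has no atoms, since the atoms of maximal mass would form a finite invariant set. By the Oxtoby--Ulam theorem \cite{OU}, a non-atomic probability measure of full support on a closed connected manifold is the image of the normalized volume under a homeomorphism.
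\end{proof}

\section{Appendix: technical proofs}\label{s:app}

We prove Lemma~\ref{l:geom}, with the notation of Section~\ref{s:A}.

\subsection{Distortion}
For $g\in\supp\mu$ and $x\in M$, put $\hat g_x=\exp_{gx}^{-1}\circ\,g\circ\exp_x$. These maps are defined on balls of a fixed radius, on which
\[
\|D_v\hat g_x-D_xg\|\le C|v|^\alpha .
\]
Given $g_1,\dots,g_q\in\supp\mu$ and $x\in M$, let $f_{s,t}$ be the composition of these local maps from time $s$ to time $t$ along the orbit $x_t=g_t\cdots g_1x$. Put
\[
p=\max(d+1,2/\alpha),\qquad A_0=2+(p+5)/\alpha .
\]

\begin{lemma}\label{l:dist}
Let $n$ be large, $q\le(L+1)n$ and $k\ge\log n$. Suppose that $\|D_0f_{s,t}\|\le e^k$ for $0\le s\le t\le q$. Then for $|v|\le r:=e^{-A_0k}$, the points $v_t=f_{0,t}(v)$ are defined and
\[
|v_t|\le e^{-pk},\qquad\|D_{v_s}f_{s,t}-D_0f_{s,t}\|\le e^{-pk}.
\]
\end{lemma}

\begin{proof}
Let $r'=2e^kr$, so that $r'\le e^{-(p+5)k/\alpha}\le e^{-pk}$. We argue by induction on $t$. Assume that $|v_s|\le r'$ for all $s<t$ and all $|v|\le r$. Each factor of $D_{v_s}f_{s,t}$ differs from the corresponding factor of $D_0f_{s,t}$ by at most $\eta=Ce^{-(p+5)k}$. Expand the product. A term containing $i$ of these differences has norm at most $\eta^ie^{(i+1)k}$. Since $q\le(L+1)e^k$, for large $n$ we get
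\[
\|D_{v_s}f_{s,t}-D_0f_{s,t}\|\le e^k\big((1+\eta e^k)^q-1\big)\le2q\eta e^{2k}\le e^{-pk}.
\]
In particular $f_{0,t}$ is $2e^k$-Lipschitz on the ball of radius $r$. Hence $|v_t|\le r'$, and the induction continues.
\end{proof}

\subsection{Proof of Lemma~\ref{l:geom}(i)}
If $\cE(b,x)\le k$, then Lemma~\ref{l:dist} applies to $b$. Let $y=\exp_xv$ with $|v|\le r$. The derivatives of the exponential maps at the points $v_t$ are nearly isometric. Since the first term of $\cE(b,x)$ is non-negative, it increases by at most $1$ when $x$ is replaced by $y$.

We have $|v_t|^\alpha\le n^{-2}$, so each of the $n$ summands in the second term changes by at most $Cn^{-2}$. This proves (i) for any $A\ge A_0$. The same estimate in the charts gives
\begin{equation}\label{e:vol}
\|\Lambda^{c+1}D_vf_{0,n}\|\le e^{k+1-\kappa n}\qquad(|v|\le r).
\end{equation}

\subsection{Proof of Lemma~\ref{l:geom}(ii)}
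Let $u$ consist of $q$ maps. Since $\cE(u,x)\le k$, Lemma~\ref{l:dist} applies to the whole chain. Put $\phi=f_{0,n}$ and $\psi=f_{n,q}$. For $|v|\le r$, the derivatives $D_v\phi$ and $D_{\phi(v)}\psi$ have norm at most $2e^k$, and \eqref{e:vol} holds for $\phi$.

If $c=0$, the conclusion follows from \eqref{e:vol} and the mean value inequality. Suppose $c\ge1$. The singular values of $D_xu$ are at most $e^k$, and the product of the $c$ largest is at least $e^{-k}$. Each of these $c$ values is therefore at least $e^{-ck}$. Let $V\subset T_xM$ be spanned by the corresponding singular vectors. There is a linear map $R:T_{ux}M\to V$ with $\|R\|\le e^{ck}$ such that $R\circ D_xu$ is the orthogonal projection onto $V$. Let $v^\perp$ be the component of $v$ orthogonal to $V$, and put
\[
\Theta(v)=R\psi\phi(v)+v^\perp .
\]
Then $\Theta(0)=0$, and $\|D\Theta-\mathrm{Id}\|\le e^{(c-p)k}\le1/2$ on the ball of radius $r$. So $\Theta$ is injective on this ball, its image contains the ball of radius $r/2$, and its inverse is $2$-Lipschitz.

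Let $y=\exp_xv$ with $|v|\le r/4$. Consider the curve $\gamma(s)=\Theta^{-1}(sv^\perp)$, $0\le s\le1$, and let $v'=\gamma(1)$. We have $|v-v'|\le2|R\psi\phi(v)|$, and hence
\begin{equation}\label{e:across}
|\phi(v)-\phi(v')|\le4e^{(c+1)k}\dist(ux,uy).
\end{equation}

It remains to show that $\phi$ contracts $\gamma$. At a point of $\gamma$, let $\xi$ be the velocity, and put $\zeta=D\phi\,\xi$ and $P=R\circ D\psi$. Thus $\|P\|\le2e^{(c+1)k}$. Since $R\psi\phi$ vanishes on $\gamma$, we have $P\zeta=0$. Moreover $P\circ D\phi|_V=D\Theta|_V$ is within $1/2$ of the identity of $V$, so its determinant is at least $2^{-c}$.

Suppose $\zeta\ne0$, and let $\widetilde P=(P,\langle\,\cdot\,,\zeta/|\zeta|\rangle)$, with values in $V\oplus\R$. Apply $\widetilde P\circ D\phi$ to an orthonormal basis of $V$ followed by $\xi$. The resulting matrix is block triangular, with determinant at least $2^{-c}|\zeta|$. By Hadamard's inequality, $\|\Lambda^{c+1}\widetilde P\|\le\|P\|^c$. Using \eqref{e:vol}, we obtain
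\[
|\zeta|\le2^c\|P\|^c\,\|\Lambda^{c+1}D\phi\|\,|\xi|\le e^{Ck-\kappa n}|\xi| .
\]
The curve $\gamma$ starts at $0$ and has length at most $1$, so $|\phi(v')|\le e^{Ck-\kappa n}$. Since $\dist(bx,by)=|\phi(v)|$, this and \eqref{e:across} prove (ii) for $A$ large enough.\qed

\end{document}
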